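\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Ss}{\mathbb S}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\vv}{\langle v\rangle}
\newcommand{\CalA}{\mathcal A}
\newcommand{\CalB}{\mathcal B}
\DeclareMathOperator{\Div}{div}

\begin{document}

\title[Blow-up from small perturbations]{Blow-up in Finite or Infinite Time for the
Boltzmann Equation with Small Slowly Decaying Perturbation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Boltzmann equation in $\R^3$ is studied for smooth data that are close to a global
Maxwellian and approach it slowly at spatial infinity. For every $p>5$, a generic
perturbation with all derivatives in $L^p$, however small, admits no global solution that
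stays bounded in a polynomially weighted supremum norm. This holds for hard spheres, for all
inverse power laws with or without angular cutoff, and for the Landau equation. The data may
have algebraic or Gaussian tails. For non-cutoff kernels with $0\le\gamma+2s\le2$, arbitrarily
small periodic perturbations of large period violate any prescribed hydrodynamic bounds. The
proof combines a thin, shock-free Euler wave that focuses to an arbitrary density with a
relative entropy estimate that follows the wave almost to the viscous scale.

\smallskip
\noindent{\bf Key words:} instability of the Maxwellian, wave focusing, relative entropy,
hydrodynamic bounds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The purpose of this paper is to show that a small and smooth perturbation of a global
Maxwellian in the whole space need not remain bounded. We study the Cauchy problem
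\begin{equation}\label{eq:B}
 \partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F|_{t=0}=F_0\ge0,\qquad (x,v)\in\R^3\times\R^3,
\end{equation}
with the collision operator
\[
 Q(F,F)=\int_{\R^3}\int_{\Ss^2}b(\cos\theta)|v-v_*|^\gamma\,(F'F'_*-FF_*)\dd\sigma\dd v_* .
\]
The only assumption on the kernel is
\begin{equation}\label{eq:kernel}
 -3<\gamma\le1,\qquad b\ge0,\qquad 0<\int_{\Ss^2}b(\cos\theta)\sin^2\theta\dd\sigma<\infty .
\end{equation}
It covers hard spheres, cutoff kernels, and kernels with
$b(\cos\theta)\sin\theta\sim\theta^{-1-2s}$ for any $0<s<1$. We write
$\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$ and $\vv=(1+|v|^2)^{1/2}$.

We first recall what is known near equilibrium. On a torus, the stability of $\mu$ was proved by
Ukai \cite{Ukai} under angular cutoff and by Gressman--Strain \cite{GS} without it.
Perturbations with algebraic decay in $v$ were treated by Gualdani--Mischler--Mouhot \cite{GMM}
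for hard spheres, and by Alonso--Morimoto--Sun--Yang \cite{AMSY} for non-cutoff hard potentials.
The last paper raises two questions for the non-cutoff equation: whether there is a theory of
small bounded perturbations, and whether the torus can be replaced by $\R^3$. The first was
answered on the torus in \cite{AMSY2,SS}. The second was answered in \cite{CG,CDL}, following
\cite{AMUXY1} for Gaussian tails, under smallness conditions that include integrability in $x$.
Local solutions exist without any decay in $x$ \cite{AMUXY2}. It is therefore natural to ask the
two questions together: does a uniformly small, smooth perturbation on $\R^3$ stay bounded?

For large data, the theory is conditional on such boundedness. Desvillettes--Villani \cite{DV}
derive convergence to equilibrium from bounds that are uniform in time, and
Imbert--Mouhot--Silvestre \cite{IMS} and Imbert--Silvestre \cite{IS} reduce these to bounds on the
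mass, energy and entropy densities. Recently, Euler implosions of the type found in \cite{MRRS}
were lifted to finite time singularities of the Landau and Boltzmann equations for
$\sqrt3<\gamma\le2$, see \cite{BCGJVY,JSWZZ,NC}. Golding--Henderson--Silvestre \cite{GHS} showed
that the same lifting cannot work in the physical range $\gamma\le1$. In that range we know of no
earlier example of a smooth datum, with a uniform Gaussian bound, for which the weighted supremum
norms of the solution cannot remain bounded.

Such data will be found here in every neighborhood of $\mu$. The mechanism is the focusing of sound.
Measure lengths in mean free paths, and consider a spherical wave of radius $\ell R$, thickness $\ell$
and amplitude $1/R$. It has amplitude of order one when it reaches the center, and it survives
viscous damping if $\ell\gg R$. For $\ell\approx R$ its initial $L^p$ norm is about $R^{-1+5/p}$,
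which is small when $p>5$. This is the linear effect described by Hoff--Zumbrun \cite{HZ} and
Liu--Yu \cite{LiuYu}. It does not by itself give unboundedness. The amplitude has to be carried far
beyond the linear regime, and a wave of this size normally forms a shock once $\log R$ is large
\cite{John}.

The proof has three components. The first is an Euler wave that starts as such a thin shell, forms
no shock, and reaches any prescribed density. Amplitude growth in radial flows is known from
self-similar solutions \cite{JT,MRRS}; see also \cite{AF} for norm inflation by acoustic focusing. Our wave is
not self-similar. We prescribe the density at the center and solve outward in the radius, exchanging
space and time as in control theory \cite{Li}. In this direction the time derivatives of the Riemann
invariants satisfy a cooperative system, so that monotone compression is preserved. Closely related
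gradient variables were used for supersonic flows in \cite{CEHS}. The second component is a bound on the
stress and the heat flux by the entropy dissipation. It rests on Maxwell's moment identities
\cite{Maxwell}, in the spirit of Cercignani's one-dimensional estimate \cite{Ce}. The third is a localized
and quantitative form of the relative entropy method \cite{Yau,BV,SR}. That method needs a priori control
of large velocities. Here the control is supplied by the very bound that we want to contradict.

\subsection*{Function spaces and main theorems}
Denote the entropy dissipation by
\[
 D(F)=\frac14\iiint b(\cos\theta)|v-v_*|^\gamma(F'F'_*-FF_*)\log\frac{F'F'_*}{FF_*}
 \dd\sigma\dd v_*\dd v .
\]
We use equation \eqref{eq:B} only through the local conservation laws and the local $H$-theorem,
\begin{equation}\label{eq:laws}
\begin{gathered}
 \partial_t\int\psi F\dd v+\Div_x\int v\psi F\dd v=0,\qquad \psi=1,\ v_i,\ |v|^2,\\
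 \partial_t\int F\log F\dd v+\Div_x\int vF\log F\dd v+D(F)\le0 .
\end{gathered}
\end{equation}
Throughout the paper, a solution is understood to be nonnegative and to satisfy \eqref{eq:laws} weakly
on every interval $[0,t]$, with the boundary terms at times $0$ and $t$. Smooth solutions that decay
fast enough in $v$, together with their derivatives, have this property. No uniqueness is assumed.

For $U=(c,u)\in(0,\infty)\times\R^3$ let
\[
 M_U(v)=(2\pi)^{-3/2}\exp\Big(-\frac{|v-u|^2}{2c^2}\Big).
\]
This Maxwellian has density $c^3$ and temperature $c^2$, and $M_{U_*}=\mu$ for $U_*=(1,0)$.
Let $W(v)$ be either $\vv^l$ with $l>9-\gamma$, or $\mu^{-1/2}$. Define
\[
 X_p=\big\{F_0\ge0:\ W\,\partial_{x,v}^{\,j}(F_0-\mu)\in L^p(\R^6)\ \text{ for every multi-index } j\big\}.
\]
These seminorms make $X_p$ a complete metric space. The first result is the generic loss of boundedness.

\begin{thm}\label{thm:generic}
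Assume \eqref{eq:kernel} and let $5<p<\infty$. There is a dense $G_\delta$ subset of $X_p$ such that, for
$F_0$ in this subset and any $k>9-\gamma$, the problem \eqref{eq:B} has no global solution with
\begin{equation}\label{eq:bounded}
 \sup_{t\ge0}\ \sup_{x,v}\ \vv^kF(t,x,v)<\infty .
\end{equation}
Moreover, every neighborhood of $\mu$ in $X_p$ contains a local Maxwellian with this property.
\end{thm}

It follows from a statement about one wave on a finite time interval. Here $B_L$ is the ball $|x|<L$.

\begin{thm}\label{thm:wave}
Assume \eqref{eq:kernel}. Let $5<p<\infty$, $k>9-\gamma$, $K\ge1$, $n\in\mathbb N$ and $\varepsilon>0$.
There exist $T,L,\eta>0$ and a smooth, spherically symmetric $U_0(x)$ with
\[
 \operatorname{supp}(U_0-U_*)\subset B_L,\qquad
 \|U_0-U_*\|_{W^{n,p}}+\|U_0-U_*\|_{W^{n,\infty}}\le\varepsilon,
\]
such that the following holds. If $\vv^k|F_0-M_{U_0}|\le\eta$ on $B_L\times\R^3$, then no solution of
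\eqref{eq:B} satisfies $\vv^kF\le K$ on $[0,T]\times\R^6$.
\end{thm}

Since $F_0$ is arbitrary outside $B_L$, it may be periodic. Hence the smallness threshold in the
bounded theory on the torus cannot be chosen uniformly in the period, even if smallness of any finite
number of derivatives is imposed. The last result shows that the growth is visible in the hydrodynamic quantities.

\begin{thm}\label{thm:hydro}
In addition to \eqref{eq:kernel}, suppose that $b(\cos\theta)$ is comparable to $|\sin(\theta/2)|^{-2-2s}$
with $0<s<1$ and $0\le\gamma+2s\le2$. Let $A\ge1$, $n\in\mathbb N$ and $\varepsilon>0$. There exist $T>0$
and a smooth periodic $U_0$ with $\|U_0-U_*\|_{W^{n,\infty}}\le\varepsilon$ such that no smooth periodic
solution with datum $M_{U_0}$, rapidly decaying in $v$ with its derivatives, satisfies
\begin{equation}\label{eq:hydro}
 \frac1A\le\int F\dd v\le A,\qquad\int|v|^2F\dd v\le A,\qquad\int F\log F\dd v\le A
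 \qquad\text{on }[0,T]\times\R^3 .
\end{equation}
\end{thm}

\begin{rmk}
Theorem \ref{thm:generic} says that boundedness is lost in finite or in infinite time. We do not decide
which. In particular, finite time blow-up from smooth, rapidly decaying data for physical kernels is not
proved here, and nothing is claimed about large data on a fixed torus or about $2<p\le5$.
Theorems \ref{thm:generic} and \ref{thm:wave} also hold for the Landau equation with
$-3\le\gamma\le1$, see Remark \ref{rmk:Landau}.
\end{rmk}

Section \ref{sec:basic} contains the estimates in the velocity variable. The converging wave is
constructed in Section \ref{sec:wave}, and the relative entropy estimate is derived in Section
\ref{sec:entropy}. The three theorems are proved in Section \ref{sec:proofs}.

\section{Some estimates in the velocity variable}\label{sec:basic}

In this section $F=F(v)$ and $M=M_U$, $U=(c,u)$, satisfy
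\begin{equation}\label{eq:apriori}
 0\le F\le K\vv^{-k},\qquad k>9-\gamma,\qquad 1\le c\le N,\qquad |u|\le N .
\end{equation}
Constants depend only on $K,k,N$ and the kernel. Note that $k>8$. We put $\xi=(v-u)/c$ and
\[
 h=\int\Big(F\log\frac FM-F+M\Big)\dd v,\qquad
 J=\int v\Big(F\log\frac FM-F+M\Big)\dd v .
\]

\begin{lem}\label{lem:basic}
For every $\Lambda\ge1$,
\[
 \int(\sqrt F-\sqrt M)^2\dd v\le h\le C,\qquad
 \int\vv^2|F-M|\dd v\le C\sqrt h,\qquad
 |J|\le\Lambda h+C\Lambda^{6-k}.
\]
\end{lem}

\begin{proof}
The integrand of $h$ lies between $(\sqrt F-\sqrt M)^2$ and $C\vv^{2-k}$. This gives the first estimate,
and also the third after splitting the integral at $|v|=\Lambda$. The second follows from the
Cauchy--Schwarz inequality, because $F$ and $M$ have bounded fourth moments.
\end{proof}

The next estimate is the only place where the collision kernel enters the proof of Theorem \ref{thm:wave}. Let
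\[
 \CalA(\xi)=\xi\otimes\xi-\tfrac13|\xi|^2I,\qquad \CalB(\xi)=(|\xi|^2-5)\xi .
\]

\begin{prop}\label{prop:flux}
Under \eqref{eq:kernel} and \eqref{eq:apriori},
\[
 \Big|\int F\CalA(\xi)\dd v\Big|+\Big|\int F\CalB(\xi)\dd v\Big|\le C\big(h+\sqrt{D(F)}\,\big).
\]
\end{prop}

\begin{proof}
Let $b_0=\min\{b,1\}$ and $\lambda=\frac32\int_{\Ss^2}b_0\sin^2\theta\dd\sigma>0$. Averaging over the
azimuthal angle gives, for every unit vector $\omega$,
\[
 \int_{\Ss^2}b_0(\omega\cdot\sigma)\big(\CalA(\sigma)-\CalA(\omega)\big)\dd\sigma=-\lambda\CalA(\omega).
\]
Let $\Phi$ be either $\Phi_1=\CalA(\xi-\xi_*)$ or $\Phi_2=\CalA(\xi-\xi_*)(\xi+\xi_*)$. A collision keeps
$\xi+\xi_*$ and replaces $\xi-\xi_*$ by $|\xi-\xi_*|\sigma$. Therefore
\[
 -\lambda\iint FF_*\Phi=\iiint b_0FF_*(\Phi'-\Phi)=\frac12\iiint b_0(FF_*-F'F'_*)(\Phi'-\Phi).
\]
We have $|\Phi|+|\Phi'|\le C|v-v_*|^2\langle v+v_*\rangle$ and
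$(X-Y)^2\le\frac12(X+Y)(X-Y)\log(X/Y)$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:pair}
 \Big|\iint FF_*\Phi\Big|^2\le CD(F)\iint FF_*|v-v_*|^{4-\gamma}\langle v+v_*\rangle^2\le CD(F),
\end{equation}
where $k>9-\gamma$ is used in the last step.

Put $\rho=\int F\dd v$, $j=\int F\xi\dd v$ and $\Pi=\int F(\xi\otimes\xi-I)\dd v$. Expanding the
polynomials, we find
\[
 \iint FF_*\Phi_1=2\rho\int F\CalA-2\CalA(j),\qquad
 \iint FF_*\Phi_2=\frac43\Big(\rho\int F\CalB+\Pi j-2(\operatorname{tr}\Pi)j\Big).
\]
Both $j$ and $\Pi$ vanish when $F=M$, so $|j|+|\Pi|\le C\sqrt h$ by Lemma \ref{lem:basic}. This proves
the proposition when $\rho\ge\frac12$. When $\rho<\frac12$ we have
$h\ge(c^{3/2}-\sqrt\rho)^2\ge(1-2^{-1/2})^2$, and it suffices to note that the left side is bounded.
\end{proof}

\begin{rmk}\label{rmk:Landau}
Let $\nabla_\omega$ be the spherical gradient in $\omega=(v-v_*)/|v-v_*|$ at fixed $|v-v_*|$ and $v+v_*$.
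The Landau dissipation is a positive multiple of $\iint|v-v_*|^\gamma|\nabla_\omega\sqrt{FF_*}|^2$.
Since $\Phi$ is a spherical harmonic of degree two in $\omega$, we have
$6\iint FF_*\Phi=\iint\nabla_\omega(FF_*)\cdot\nabla_\omega\Phi$, and the Cauchy--Schwarz inequality
gives \eqref{eq:pair} again. The rest of the proof of Theorems \ref{thm:generic} and \ref{thm:wave} is unchanged.
\end{rmk}

\section{Construction of the converging wave}\label{sec:wave}

We consider the isentropic Euler equations of a monatomic gas, in units where $c$ is the sound speed and
$c^3$ is the density. The main result of this section is the following.

\begin{prop}\label{prop:Euler}
Let $N\ge2$, $5<p<\infty$ and $0<\delta<1$. For all sufficiently large $R$ there is a Lipschitz,
spherically symmetric $U=(c,u)$ on $[-R,0]\times\R^3$, equal to $U_*$ for $|x|\ge2R^4$, such that
\begin{enumerate}
\item[(i)] $1\le c\le N$ and $|u|\le N/2$, and $U(0,x)=(N,0)$ for $|x|\le1$;
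\item[(ii)] $\int_{-R}^0\|\nabla_xU\|_{L^\infty}\dd t\le\delta\log R$, and
 $\|\nabla_xU(t)\|_{L^2}^2\le R^\delta$ for every $t$;
\item[(iii)] $\|U(-R)-U_*\|_{L^p}\le R^{-1+2/p+\delta}$;
\item[(iv)] the residual
 $e=\big(\partial_tc+u\cdot\nabla c+\frac c3\Div u,\ \partial_tu+u\cdot\nabla u+3c\nabla c\big)$
 satisfies $\int_{-R}^0\|e\|_{L^2}\dd t\le R^{-1}$.
\end{enumerate}
\end{prop}

In this section constants depend only on $N$ and $p$. We set $r_0=1/R$ and $R_0=R^{\delta_0}$, where
$\delta_0\in(0,\frac12)$ is chosen at the end, and we always assume that $R$ is large.

\subsection{Evolution in the radial variable}
Let $r=|x|$ and let $u$ now denote the radial velocity. Introduce
\[
 z=3c-u,\qquad y=3c+u,\qquad m=-\frac uc,\qquad \lambda_\pm=c\pm u=c(1\mp m),\qquad
 S=-2uc=\frac{z^2-y^2}6 .
\]
The radial Euler equations are
\begin{equation}\label{eq:radial}
 z_t-\lambda_-z_r=\frac Sr,\qquad y_t+\lambda_+y_r=\frac Sr .
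\end{equation}
We regard $r$ as the evolution variable. With $\partial_\pm=\partial_r\pm\lambda_\pm^{-1}\partial_t$,
the system becomes
\begin{equation}\label{eq:side}
 \partial_-z=-\frac{z-y}{(1+m)r},\qquad \partial_+y=\frac{z-y}{(1-m)r}.
\end{equation}
The integral curves of $\partial_-$ and $\partial_+$ will be called incoming and outgoing
characteristics. Put $\alpha=z_t$ and $\beta=y_t$. We differentiate \eqref{eq:radial} in $t$ and use
$3\lambda_-=2z-y$ and $3\lambda_+=2y-z$ to obtain
\begin{align}
 \partial_-\alpha&=-\frac{(2\alpha-\beta)\alpha}{3\lambda_-^2}
   -\frac{(3+m^2)\alpha-(3-m^2)\beta}{3(1+m)^2r},\label{eq:alpha}\\
 \partial_+\beta&=\frac{(2\beta-\alpha)\beta}{3\lambda_+^2}
   -\frac{(3+m^2)\beta-(3-m^2)\alpha}{3(1-m)^2r}.\label{eq:beta}
\end{align}
We will also use the following form of the first equation in \eqref{eq:side}:
\begin{equation}\label{eq:cross}
 (\lambda_-^{-1}+\lambda_+^{-1})\,\alpha=\partial_+z+\frac{z-y}{(1+m)r}.
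\end{equation}

Let $\kappa>0$ be a small number that depends only on $N$. Choose $T_0$ and a smooth function $Y$ on
$(-\infty,0]$ with
\[
 Y=3\ \text{ on }(-\infty,-T_0],\qquad Y=3N\ \text{ on }[-1,0],\qquad 0\le|t|\,Y'(t)\le\kappa .
\]
Let $0\le\chi\le1$ be smooth, with $\chi=0$ on $(-\infty,1]$ and $\chi=1$ on $[2,\infty)$. We solve
\eqref{eq:side} for $t\le0$ and $r\ge r_0$, starting from $z=y=Y(t)$ at $r=r_0$. As $r$ increases, the
incoming characteristics enter the domain through $t=0$ and the outgoing ones leave it. The boundary value
$Z(r)=z(0,r)$ is determined by
\begin{equation}\label{eq:bc}
 rZ'=-\big(1-\chi(r/R_0)\big)\frac{Z-y}{1+m}\Big|_{t=0}-2\chi(r/R_0)\,(Z-3).
\end{equation}
By \eqref{eq:radial}, this says that $\alpha(0,r)=0$ for $r\le R_0$.

The data are smooth and are constant near the corner. The usual iteration along characteristics \cite{LY},
in which \eqref{eq:bc} is integrated as an ordinary differential equation, gives a unique smooth solution for
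$r$ near $r_0$. It continues as long as $c$ stays in a compact subset of $(0,\infty)$, $|m|\le\frac14$, and
$\alpha,\beta$ stay bounded. We work on the maximal interval of $r\le2R^4$ on which the solution exists with
$|m|<\frac14$. The lemmas below give $|m|\le\frac18$ and bound $\alpha$ and $\beta$ there. Consequently the
solution reaches $r=2R^4$.

Along its characteristics each of $z,y$ moves toward the other, and $Z$ moves toward $y$ and $3$. Hence
$z,y\ge3$, and $\sup_t\max\{z,y\}$ is nonincreasing in $r$. In particular $1\le c\le N$. By finite speed of
propagation,
\begin{equation}\label{eq:constant}
 z=y=3\ \text{ if }\ t+r\le-T_0,\qquad z=y=3N\ \text{ if }\ -1+\frac{r-r_0}N\le t\le0 .
\end{equation}
Finally, \eqref{eq:radial} shows that the three-dimensional gradient satisfies
\begin{equation}\label{eq:grad}
 |\nabla_xU|\le C\big(|\alpha|+|\beta|+|u|/r\big).
\end{equation}

\subsection{The inner region}

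\begin{lem}\label{lem:inner}
If $\kappa$ is small enough, then $0\le m\le\frac18$ and $|\nabla_xU|\le C/(1+r)$ for $r\le R_0$. Moreover,
there is $\nu=\nu(N)>0$ such that at $r=R_0$
\begin{equation}\label{eq:exit}
 0\le z-3,\ y-3,\ r\beta\le CR_0^{-\nu},\qquad 0\le r\alpha\le C .
\end{equation}
\end{lem}

\begin{proof}
{\bf Step 1. Monotonicity.} View \eqref{eq:alpha}--\eqref{eq:beta} as a linear system for $(\alpha,\beta)$,
with the quadratic terms placed on the diagonal. Its off-diagonal coefficients are positive. The data are
$\alpha=\beta=Y'\ge0$ at $r=r_0$ and $\alpha=0$ at $t=0$. Thus $\alpha,\beta\ge0$. Conservation of mass
gives $\partial_r(r^2c^3u)=-r^2\partial_tc^3\le0$, and $u=0$ at $r=r_0$. Hence $m\ge0$, that is, $y\le z$.

It follows that $\lambda_-\ge1$ and $\frac34\le\lambda_+\le N$, that $Z$ is nonincreasing, and that
$\partial_-z\le0\le\partial_+y$. Suppose that the outgoing characteristic through $(t,r)$ starts from
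$(-\tau,r_0)$. Then
\[
 |t|+\frac{r-r_0}N\le\tau\le|t|+\frac{4r}3,
\]
and
\begin{equation}\label{eq:mono}
 Y(-\tau)\le y\le z\le Z(r),\qquad z\le Y(t+r)\ \text{ if }\ t+r\le0 .
\end{equation}
The solution is constant where $\tau\le1$. So we may assume $\tau\ge1$, and then $r\le2N\tau$.

{\bf Step 2. The boundary value.} Let $G(r)=Z(r)-Y(-r)$, which vanishes for $r\le1$, and let
$\vartheta=1/(4N)$. For $r\ge1$ follow the outgoing characteristic that ends at $(0,r)$. At the radius
$\vartheta r$ its time is at most $-(1-\vartheta)r/N\le-2\vartheta r$. So $y\le Y(-\vartheta r)$ there, by
\eqref{eq:mono}. From this point on,
\[
 z\le Z(\vartheta r)\le V:=Y(-\vartheta r)+G(\vartheta r)_+ .
\]
By \eqref{eq:side}, the derivative of $V-y$ with respect to the logarithm of the radius is at least
$-2(V-y)$. Therefore
\[
 y(0,r)\le Y(-\vartheta r)+(1-\vartheta^2)\,G(\vartheta r)_+ .
\]
We insert this in $rZ'\le-\frac12(Z-y)$ and use $|t|Y'\le\kappa$. The result is
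\begin{equation}\label{eq:G}
 rG'(r)\le-\tfrac12\Big(G(r)-(1-\vartheta^2)G(\vartheta r)_+\Big)+C\kappa\,\mathbf 1_{\{r\le T_0/\vartheta\}} .
\end{equation}
At the first radius where $G$ reaches a level $g>0$, the right side is at most $-\vartheta^2g/2+C\kappa$,
while the left side is nonnegative. Thus $G\le C\kappa$.

Next fix $\nu>0$ with $1-(1-\vartheta^2)\vartheta^{-\nu}>2\nu$. Suppose that $r^\nu G$ reaches a positive
level for the first time at some $r>T_0/\vartheta$. Then $G(\vartheta r)_+\le\vartheta^{-\nu}G(r)$, and
\eqref{eq:G} gives $(r^\nu G)'<0$, which is impossible. Hence
\begin{equation}\label{eq:decay}
 Z(r)-3\le C\,T_0^\nu\,r^{-\nu}\qquad\text{for }T_0\le r\le R_0 .
\end{equation}

{\bf Step 3. The Mach number.} We claim that
\begin{equation}\label{eq:osc}
 0\le z-y\le z-Y(-\tau)\le C\kappa\,\frac r\tau .
\end{equation}
If $r\le\tau/5$, then $t+r\le-\tau+7r/3\le-\tau/2$, and \eqref{eq:mono} gives $z-Y(-\tau)\le5\kappa r/\tau$.
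If $r\ge\tau/5$, then $z\le Y(-r)+C\kappa\le Y(-\tau)+C\kappa$ by Step 2. This proves \eqref{eq:osc}. Since
$2mc=z-y$ and $r\le2N\tau$, we obtain $m\le\frac18$ for small $\kappa$. We also obtain $|u|\le C\min\{r,1\}$.

{\bf Step 4. The outgoing derivative.} Let $P=r\beta$. From \eqref{eq:beta} and $\alpha,\beta,m\ge0$ we get
$\partial_+P\le2P^2/r+2\alpha$. From \eqref{eq:cross} and \eqref{eq:side} we get
$\alpha\le N\partial_+(z+y)$. Integration along an outgoing characteristic gives
\begin{equation}\label{eq:P}
 P\le r_0Y'(-\tau)+4N\big(z-Y(-\tau)\big)+2\int_{r_0}^rP^2\,\frac{\mathrm dr'}{r'} .
\end{equation}
By \eqref{eq:osc}, the sum of the first two terms is at most $C_0\kappa r/\tau$, with $C_0=C_0(N)\ge1$. We now
fix $\kappa$ so that, in addition, $16NC_0\kappa\le1$. A continuity argument in \eqref{eq:P} yields
$P\le2C_0\kappa r/\tau$. In particular,
\[
 \beta\le1,\qquad P\le1,\qquad 2\int_{r_0}^rP\,\frac{\mathrm dr'}{r'}\le\frac12 .
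\]
Now take a characteristic that reaches $r=R_0$. Then $\tau\ge R_0/(2N)\ge5T_0$. On it we have $z=3$ for
$r\le\tau/5$ by Step 3 and \eqref{eq:constant}, and $z-3\le CR_0^{-\nu}$ for $r\ge\tau/5$ by
\eqref{eq:decay}. Taking the supremum in \eqref{eq:P} and absorbing the integral, we find $P\le CR_0^{-\nu}$.

{\bf Step 5. The incoming derivative.} By \eqref{eq:alpha}, $\partial_-\alpha<0$ whenever $\alpha>\beta$.
Hence $\alpha\le1$. For $q=r\alpha$, the same equation together with $P\le1$ and $\lambda_-\le2N$ gives
\[
 r\,\partial_-q\le-\frac{q^2}{6N^2}+2q+1 .
\]
Since $q\le1$ where the incoming characteristics start, $q\le C$. The bound on $\nabla_xU$ now follows from
\eqref{eq:grad}.
\end{proof}

\subsection{The outer region}
The equations are invariant under dilations of $(t,r)$, and so are $q=r\alpha$ and $P=r\beta$. In this
subsection we divide $t$ and $r$ by $R_0$, so that $1\le r\le r_1:=2R^4/R_0$. Let $E=CR_0^{-\nu}$ be the bound
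in \eqref{eq:exit}. The essential point is that
\begin{equation}\label{eq:small}
 E\log r_1\to0\qquad\text{as }R\to\infty .
\end{equation}
Put $d=t+r+\frac14$. By \eqref{eq:constant} the solution is constant for $d\le\frac18$. So only the region
$\frac18\le d\le\frac54r$ has to be considered. We first show that the wave remains a thin shell.

\begin{lem}\label{lem:amp}
In this region, $0\le z-3,\ y-3\le CE\,r^{-1}d^{-1/4}$.
\end{lem}

\begin{proof}
Let $a=1/\log r_1$, so that $1\le r^a\le3$, and define
\[
 \bar z=25E\,r^a\Big(\frac3{2rd^{1/4}}-\frac{d^{3/4}}{r^2}\Big),\qquad
 \bar y=25E\,r^a\,\frac{d^{3/4}}{r^2}.
\]
Then $\bar z$ is comparable to $Er^{-1}d^{-1/4}$, and $\bar y$ is comparable to $(d/r)\bar z$. Moreover
$|\bar z_t|\le C\bar z$, $|\bar y_t|\le C\bar y$, and
\[
 (\partial_r-\partial_t)\bar z+\frac{\bar z-\bar y}r=\frac{a\bar z}r,\qquad
 (\partial_r+\partial_t)\bar y-\frac{\bar z-\bar y}r=\frac{a\bar y}r .
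\]
We claim that $z-3<\bar z$ and $y-3<\bar y$. This is true on $d=\frac18$. It is true on $r=1$, where
$\bar z,\bar y\ge5E$. On $t=0$, the maximum principle and \eqref{eq:bc} give $Z-3\le4Er^{-2}$, whereas
$\bar z\ge5Er^{-5/4}$.

Up to the first radius at which the claim fails, we have $|m|+|\lambda_\pm-1|\le CE/r$. By
\eqref{eq:small},
\[
 \partial_-\bar z+\frac{\bar z-\bar y}{(1+m)r}\ge(a-CE)\frac{\bar z}r>0,\qquad
 \partial_+\bar y-\frac{\bar z-\bar y}{(1-m)r}\ge(a-CE)\frac{\bar y}r>0,
\]
where we used $|m|\bar z\le CE\bar y$ in the second inequality. Comparison with \eqref{eq:side} shows that
$\partial_-(\bar z-z)>0$ at a first point where $z-3=\bar z$, and that $\partial_+(\bar y-y)>0$ at a first point
where $y-3=\bar y$. Both are impossible.
\end{proof}

The sign of $\alpha$ is lost in the outer region. The next lemma shows that its negative part is too
small to produce a shock.

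\begin{lem}\label{lem:der}
In the same region,
\[
 -\frac{CE}d\le q\le\frac C{1+\log r},\qquad |P|\le\frac{CE}r .
\]
Furthermore, $\int_1^{r_1}|\nabla_xU|^2r^2\dd r\le C$ for every $t\le0$.
\end{lem}

\begin{proof}
We assume that $|P|\le\Gamma E/r$ up to some radius, with a constant $\Gamma\ge2$ to be chosen, and we
improve this bound. Until $\Gamma$ is fixed, all other constants are independent of it. By \eqref{eq:alpha} and
Lemma \ref{lem:amp},
\begin{equation}\label{eq:q}
 \partial_-q=-\frac{2q^2}{3\lambda_-^2r}+O(\Gamma Er^{-2})\,(1+|q|).
\end{equation}
An incoming characteristic starts at some radius $r_s$. Either $r_s=1$ and $0\le q\le C$ there, or it starts
on $t=0$, where $|q|=|\lambda_-rZ'+S|\le CE/r_s$. Since $\partial_-d=O(E/r)$, we have $d\le2r_s$ along it.

Let $q_0=C\Gamma E/r_s$, with $C$ large. Consider an interval on which $-2q_0\le q\le0$ and which begins at
$r_s$ or at a zero of $q$. The initial value and the last term of \eqref{eq:q} contribute at least $-q_0$ to
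$q$. The quadratic term contributes at least $-4q_0^2\log r_1$, which exceeds $-q_0$ by \eqref{eq:small}. Hence
\begin{equation}\label{eq:qlower}
 q\ge-2q_0\ge-C\Gamma E/d .
\end{equation}
For large $R$, \eqref{eq:q} also gives $\partial_-q\le-q^2/(3r)+C\Gamma Er^{-2}$. The function
$C'/(1+\log r)$, with $C'\ge6$ large, is a strict supersolution and dominates the starting values. This proves the
upper bound on $q$.

Now consider the outgoing characteristic that ends at $(t,r)$. Along it $\partial_+d\ge1.9$. So its part in
$d\ge\frac18$ has radii between $r/3$ and $r$. This part begins on $d=\frac18$ or at radius $1$, and in both cases
$|P|\le3E/r$ at the starting point. On this part, \eqref{eq:cross} and \eqref{eq:beta} give
\[
 2\alpha=\partial_+z+O(E/r)|\alpha|+O(E/r^2),\qquad
 \partial_+P=\alpha+O(\Gamma E/r)\big(|\alpha|+|P|/r\big).
\]
By \eqref{eq:qlower} we have $|\alpha|\le\alpha+C\Gamma E/r$. Integrating the first identity, we obtain
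$\int|\alpha|\le C\Gamma E$, and then $|\int\alpha|\le C(E+\Gamma E^2)/r$. The second identity now gives
\[
 |P|\le\big(C_1+C\Gamma^2E\big)\frac Er .
\]
We take $\Gamma=2C_1+2$. For large $R$ this improves the assumed bound, which therefore holds throughout.

For the last assertion, fix $t$. By \eqref{eq:qlower}, $\int q_-\dd r\le CE\log r_1$. By \eqref{eq:radial},
an integration by parts and Lemma \ref{lem:amp},
\[
 \int\frac q{\lambda_-}\dd r=\int\Big(rz_r+\frac S{\lambda_-}\Big)\dd r=O(E\log r_1).
\]
Hence $\int q^2\dd r\le C\int|q|\dd r\le C$. Since $|\beta|+|u|/r\le CEr^{-2}$, the claim follows from
\eqref{eq:grad}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Euler}}
We return to the original variables and restrict to $-R\le t\le0$. For $r<r_0$ set $U=(Y(t)/3,0)$. For
$r\ge R^4$ replace $U$ by $U_*+(1-\chi(r/R^4))(U-U_*)$. The resulting function is Lipschitz. It satisfies (i) by the
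maximum principle, the bound on $m$ and \eqref{eq:constant}.

The residual is supported in the two modified regions. The ball $r<r_0$ contributes at most $CR^{-3/2}$ to the
integral in (iv). In the shell $R^4\le r\le2R^4$ we have $|U-U_*|\le CR_0^{5/4}R^{-5}$ and
$|\nabla_xU|\le CR^{-4}$, both before and after the modification. So $|e|\le CR_0^{5/4}R^{-9}$ there, and the
shell contributes at most $CR_0^{5/4}R^{-2}$. This proves (iv).

By Lemmas \ref{lem:inner}, \ref{lem:amp} and \ref{lem:der},
\[
 |\nabla_xU|\le\frac C{(1+r)\big(1+\log_+(r/R_0)\big)},\qquad \|\nabla_xU(t)\|_{L^2}^2\le CR_0 .
\]
By \eqref{eq:constant}, $\nabla_xU(t)$ is supported in $r\ge|t|-T_0$. Therefore
\[
 \int_{-R}^0\|\nabla_xU\|_{L^\infty}\dd t\le C\big(1+\delta_0\log R+\log\log R\big).
\]
Finally, $d^{-p/4}$ is integrable at infinity, so Lemma \ref{lem:amp} gives
\[
 \|U(-R)-U_*\|_{L^p}^p\le CR_0^3\,(R/R_0)^{2-p}.
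\]
The constants do not depend on $\delta_0$. Properties (ii) and (iii) follow by taking $\delta_0$ small and then
$R$ large. \qed

\section{Relative entropy estimate}\label{sec:entropy}

We now compare a bounded solution of \eqref{eq:B} with an approximate Euler flow. In the units of
\eqref{eq:B}, the residual of $U=(c,u)$ is
\begin{equation}\label{eq:res}
 e=(e_0,e_1)=\Big(\partial_tc+u\cdot\nabla c+\frac c3\Div u,\ \ \partial_tu+u\cdot\nabla u+5c\nabla c\Big).
\end{equation}

\begin{prop}\label{prop:entropy}
Let $F$ be a solution and let $U$ be Lipschitz on $[0,T]\times\R^3$. Suppose that \eqref{eq:apriori} holds at
every point. For $\Lambda\ge1$ put
\[
 H(t)=\int_{\R^3}h(t,x)\,\varphi(x)\dd x,\qquad\varphi(x)=\exp\Big(-\frac{|x|}{\Lambda T}\Big).
\]
There is a constant $C$, depending only on $K,k,N$ and the kernel, such that
\[
 H(T)\le C\exp\Big(C\int_0^T\|\nabla_xU\|_{L^\infty}\dd t\Big)
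 \bigg[H(0)+\int_0^T\|\nabla_xU\|_{L^2}^2\dd t+\Big(\int_0^T\|e\|_{L^2}\dd t\Big)^2+T^3\Lambda^{8-k}\bigg].
\]
\end{prop}

\begin{proof}
The function $\log M_U$ is a combination of $1,v,|v|^2$ with bounded Lipschitz coefficients. Hence
\eqref{eq:laws} implies
\[
 \partial_th+\Div_xJ+D(F)\le-\int(F-M_U)(\partial_t+v\cdot\nabla_x)\log M_U\dd v .
\]
Since $\log M_U=-|\xi|^2/2$ up to a constant and $v=u+c\xi$, we compute
\[
 (\partial_t+v\cdot\nabla_x)\log M_U
 =\CalA(\xi):\nabla u+\CalB(\xi)\cdot\nabla c+\frac{\xi\cdot e_1+|\xi|^2e_0}c .
\]
The integrals of $M_U\CalA$ and $M_U\CalB$ vanish. We apply Proposition \ref{prop:flux} and Lemma
\ref{lem:basic}, and absorb $\sqrt{D(F)}$ by Young's inequality. This gives
\[
 \partial_th+\Div_xJ\le C|\nabla_xU|\,h+C|\nabla_xU|^2+C|e|\sqrt h .
\]
We may test this inequality with $\varphi$, because $h$ and $J$ are bounded. By Lemma \ref{lem:basic},
\[
 \int|J|\,|\nabla\varphi|\dd x\le\frac HT+CT^2\Lambda^{8-k}.
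\]
Let $H^*=\sup_{[0,T]}H$, which is finite. Gronwall's lemma yields
\[
 H^*\le C\exp\Big(C\int_0^T\|\nabla_xU\|_{L^\infty}\Big)
 \Big[H(0)+\int_0^T\|\nabla_xU\|_{L^2}^2+T^3\Lambda^{8-k}+\sqrt{H^*}\int_0^T\|e\|_{L^2}\Big].
\]
Another application of Young's inequality completes the proof.
\end{proof}

\section{Proofs of the main theorems}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:wave}}
{\bf Step 1. Choice of the wave.} Fix $N\ge2$ with $N^3\ge4K\int\vv^{-k}\dd v$. Let $C_*$ be the constant of
Proposition \ref{prop:entropy} for these $K,k,N$, and let $C_2=2C_*$. Choose $\delta>0$ with
\begin{equation}\label{eq:delta}
 (C_2+3)\,\delta<1-\frac5p .
\end{equation}
For large $R$ let $(c,u)$ be given by Proposition \ref{prop:Euler}. Put
\[
 c_s=\sqrt{5/3},\qquad \ell=R^{1+(C_2+2)\delta},\qquad T=\frac{\ell R}{c_s},\qquad
 \bar U(t,x)=(c,c_su)\Big(\frac{c_st}\ell-R,\ \frac x\ell\Big).
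\]
The components of the residual $\bar e$ of $\bar U$ in the sense of \eqref{eq:res} are those of Proposition
\ref{prop:Euler}(iv), multiplied by $c_s/\ell$ and $c_s^2/\ell$ respectively. Thus
\begin{equation}\label{eq:scaled}
 \int_0^T\|\nabla_x\bar U\|_{L^\infty}\dd t\le2\delta\log R,\qquad
 \|\nabla_x\bar U(t)\|_{L^2}^2\le C\ell R^\delta,\qquad
 \int_0^T\|\bar e\|_{L^2}\dd t\le\frac{C\ell^{3/2}}R .
\end{equation}

Let $U_0$ be the convolution of $\bar U(0)$ with a fixed nonnegative radial mollifier supported in $B_1$. By
Young's convolution inequality and Proposition \ref{prop:Euler}(iii),
\[
 \|U_0-U_*\|_{W^{n,p}}+\|U_0-U_*\|_{W^{n,\infty}}
 \le C_n\ell^{3/p}R^{-1+2/p+\delta}\le C_nR^{-1+5/p+(C_2+3)\delta}.
\]
By \eqref{eq:delta}, this is at most $\varepsilon$ for large $R$. The entropy of $M_{U_0}$ relative to
$M_{\bar U(0)}$, integrated over $x\in\R^3$, is at most
\[
 C\|U_0-\bar U(0)\|_{L^2}^2\le C\|\nabla_x\bar U(0)\|_{L^2}^2\le C\ell R^\delta .
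\]

{\bf Step 2. Choice of $\Lambda$, $L$ and $\eta$.} Since $k>8$, we can choose $\Lambda\ge1$, depending on $R$,
such that $T^3\Lambda^{8-k}\le1$. Let $h$ and $H$ be computed relative to $M_{\bar U}$. Consider any datum with
$0\le F_0\le K\vv^{-k}$. By Lemma \ref{lem:basic}, $h(0,x)\le C$. So we can choose $L$ such that $B_L$ contains the
support of $U_0-U_*$ and the region $|x|\ge L$ contributes at most $1$ to $H(0)$.

The integrand of $h$ is dominated by $C\vv^{2-k}$, and for bounded $v$ it is uniformly continuous in $F$. Hence
there is $\eta>0$ such that $\vv^k|F_0-M_{U_0}|\le\eta$ on $B_L\times\R^3$ implies
\begin{equation}\label{eq:H0}
 H(0)\le C\ell R^\delta+2 .
\end{equation}

{\bf Step 3. The contradiction.} Suppose that a solution with such a datum satisfies $\vv^kF\le K$ on $[0,T]$.
At time $T$ and for $|x|\le\ell$, the density of $M_{\bar U}$ is $N^3$, while that of $F$ is at most $N^3/4$.
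Lemma \ref{lem:basic} gives $h\ge N^3/4\ge1$ there. Since $\Lambda T\ge\ell$, it follows that $H(T)\ge\ell^3$.
On the other hand, Proposition \ref{prop:entropy} with \eqref{eq:scaled} and \eqref{eq:H0} gives
\[
 H(T)\le CR^{C_2\delta}\big(\ell^2R^{1+\delta}+\ell^3R^{-2}\big)
 \le C\ell^3\big(R^{-\delta}+R^{-1}\big).
\]
The constant does not depend on $R$ or on the solution. For large $R$ the two bounds are incompatible. \qed

\subsection{Proof of Theorem \ref{thm:generic}}
For $U$ near $U_*$, every derivative of $M_U(v)$ in $(U,v)$ is $O(e^{-|v|^2/3})$. So for small $\varepsilon$ the
data of Theorem \ref{thm:wave} satisfy
\begin{equation}\label{eq:norm}
 \|W\partial_{x,v}^{\,j}(M_{U_0}-\mu)\|_{L^p(\R^6)}\le C_n\varepsilon,\qquad|j|\le n .
\end{equation}
Take a sequence $k_i\downarrow9-\gamma$ with $\vv^{k_1}\le CW$. Let $\mathcal E_i$ be the set of $F_0\in X_p$ that
admit a global solution with $\vv^{k_i}F\le i$. A datum for which \eqref{eq:bounded} holds with some
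$k>9-\gamma$ belongs to one of these sets. By Baire's theorem, it is enough to show that each $\mathcal E_i$ is
nowhere dense.

Let $\mathcal O\subset X_p$ be open and nonempty. Multiplying $F_0-\mu$ by a cutoff function of $x$ preserves
$F_0\ge0$, so $\mathcal O$ contains a datum $F_1$ that equals $\mu$ for large $|x|$. Apply Theorem \ref{thm:wave}
with $k=k_i$ and $K=i$, and set
\[
 F_2(x,v)=F_1(x,v)+M_{U_0(x-x_0)}(v)-\mu(v),
\]
where $x_0$ is so far away that $F_1=\mu$ on $x_0+B_L$. Then $F_2\ge0$. By \eqref{eq:norm}, $F_2\in\mathcal O$
if $n$ is large and $\varepsilon$ is small. By the Sobolev embedding, every $F_0$ in a neighborhood of $F_2$
satisfies $\vv^{k_i}|F_0-F_2|\le\eta$. Theorem \ref{thm:wave} and translation invariance show that this
neighborhood does not meet $\mathcal E_i$.

For the last assertion, let $U_i$ and $L_i$ be given by Theorem \ref{thm:wave} with $k=k_i$, $K=i$, $n=n_0+i$ and
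$\varepsilon=\varepsilon_i$. Choose disjoint balls $x_i+B_{L_i}$ that tend to infinity, and put
$U=U_*+\sum_i(U_i(\cdot-x_i)-U_*)$. If $n_0$ is large and the $\varepsilon_i$ are small enough, then by
\eqref{eq:norm} the local Maxwellian $M_U$ lies in the given neighborhood of $\mu$ in $X_p$. It belongs to no
$\mathcal E_i$. \qed

\subsection{Proof of Theorem \ref{thm:hydro}}
We use the propagation of pointwise decay proved in part (1) of the main theorem of \cite{IMS}; see also
\cite[Theorem 2.2]{IS}. For the kernels of Theorem \ref{thm:hydro}, it reads as follows. There is $k_0$, depending
only on $A$ and the kernel, such that if $k\ge k_0$, if a smooth, periodic, rapidly decaying solution satisfies
\eqref{eq:hydro}, and if $F_0\le C_0\vv^{-k}$, then $F\le K\vv^{-k}$ on $[0,T]$. The constant $K$ depends only on
$A,k,C_0$ and the kernel. In particular it depends neither on $T$ nor on the period, as is also pointed out in the
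introduction of \cite{IS}.

Fix $k\ge\max\{k_0,12\}$. We may assume $\varepsilon\le\frac12$. All Maxwellians $M_U$ with $|U-U_*|\le\frac12$
obey a common bound $C_0\vv^{-k}$. Let $K\ge1$ be the corresponding constant. Apply Theorem \ref{thm:wave} with
these $k,K$ and with $p=6$, and extend $U_0$ periodically from the cube $[-2L,2L]^3$. A solution with datum $M_{U_0}$
that satisfies \eqref{eq:hydro} would obey $\vv^kF\le K$ on $[0,T]$. This contradicts Theorem \ref{thm:wave}. \qed

\end{document}
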